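\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathbf{RCD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lmm}{Lemma}[section]
\newtheorem{pbm}{Problem}[section]
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title{Three-dimensional Ricci limit spaces without infinite holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Ricci limit space, or more generally an $\RCD(K,N)$ space, of rectifiable dimension $3$. Zhou showed that $X$ can have infinitely many holes in every open set, so that it is nowhere a manifold.

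We prove a converse. At each regular point, either every neighborhood carries infinitely generated subgroups of $\pi_2(X)$ and $H_2(X;\Z)$, or some neighborhood $U$ is a locally contractible homology $3$-manifold and $U\times\R^2$ is a topological manifold. No non-collapsing assumption is made. Up to the factor $\R^2$, this answers a question of Hupp--Naber--Wang in dimension $3$. We also show that an $\RCD(K,N)$ space homeomorphic to a manifold of dimension $m\leq 4$ has rectifiable dimension $m$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Consider a measured Gromov--Hausdorff limit of complete Riemannian manifolds of a fixed dimension,
\begin{equation}
(M_i,g_i,\nu_i,p_i)\stackrel{GH}{\longrightarrow}(X,d,\nu,p),\qquad \Ric_{g_i}\geq-\lambda ,
\end{equation}
where $\nu_i$ is the normalized volume. By Cheeger--Colding \cite{cc1,cc3} and Colding--Naber \cite{cn}, there is a unique integer $n$, the rectifiable dimension, such that almost every point has $\R^n$ as its only tangent cone. We call these points regular and denote their set by $R_n(X)$. The same holds in the larger class of $\RCD(K,N)$ spaces with $N<\infty$ \cite{mn,bs}. This paper is about the topology of $X$ near $R_n(X)$.

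If the sequence does not collapse, then $R_n(X)$ has a neighborhood which is a manifold \cite{cc1}. The reason is volume monotonicity: a ball which is almost Euclidean stays so at all smaller scales, and Reifenberg's method applies.

If the sequence collapses, then an almost Euclidean ball may contain small balls which are far from Euclidean. Naber asked whether the conclusion survives.

\begin{pbm}[{\cite[Open Problem 3.4]{naber}}]
\label{pbm:naber}
Does a collapsed Ricci limit space of rectifiable dimension $n$ contain an open set of full measure which is a topological $n$-manifold?
\end{pbm}

The answer is yes for $n=1$ (see \cite{kl}), and Bru\`e--Deng \cite{bd} recently proved that it is yes for $n=2$. It is no for $n\geq4$ by Hupp--Naber--Wang \cite{hnw}, and for $n\geq 3$ by Zhou \cite{zhou1}. Zhou's three-dimensional example is obtained by removing a dense family of balls from a manifold. For each of its nonempty open subsets $U$, the images of $\pi_2(U)$ in $\pi_2(X)$ and of $H_2(U;\Z)$ in $H_2(X;\Z)$ are infinitely generated.

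Both constructions use infinitely generated homology, and one wants to know whether this is the only way in which the manifold structure can be lost.

\begin{pbm}[{\cite[Question 1.2]{hnw}}]
\label{pbm:hnw}
Is an $\RCD(K,N)$ space with finitely generated homology a topological manifold on an open dense subset?
\end{pbm}

In rectifiable dimension at least $6$, further examples of Zhou \cite{zhou2} show that topological hypotheses do not restore a manifold structure in general. Our main theorem concerns dimension $3$, the first one in which Problem \ref{pbm:naber} has a negative answer. It says that near a regular point, the only alternative to the behavior found in \cite{zhou1} is to be a factor of a manifold.

A \emph{generalized $m$-manifold} is a finite-dimensional, locally compact, separable metrizable space $Y$ which is locally contractible and satisfies $H_*(Y,Y\setminus\{y\};\Z)\cong H_*(\R^m,\R^m\setminus\{0\};\Z)$ for every $y\in Y$.

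\begin{thm}
\label{thm:main}
Let $(X,d,\nu)$ be an $\RCD(K,N)$ space of rectifiable dimension $3$, where $N<\infty$, and let $x\in R_3(X)$. Then exactly one of the following holds.
\begin{enumerate}[(a).]
\item The point $x$ has an open neighborhood $U$ which is a generalized $3$-manifold, and $U\times\R^2$ is a topological $5$-manifold.
\item For every open neighborhood $U$ of $x$, both $\im(\pi_2(U)\to\pi_2(X))$ and $\im(H_2(U;\Z)\to H_2(X;\Z))$ are infinitely generated.
\end{enumerate}
\end{thm}

\begin{rmk}
Conclusion (a) holds at all points of $U$, including the singular ones, which may be dense. The proof uses no information about the tangent cones at these points. In a collapsed space, tangent cones need not be metric cones, and the singular set can have Hausdorff dimension larger than $n$ \cite{pw}. So even the fact that $U$ has topological dimension $3$ is part of the conclusion.
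\end{rmk}

\begin{coro}
\label{coro:hnw}
Let $X$ be an $\RCD(K,N)$ space of rectifiable dimension $3$. Assume that $H_2(X;\Z)$ is finitely generated, or that $\pi_2(X)$ is finitely generated, or that $X$ is locally contractible. Then there is an open dense set $\Omega\supset R_3(X)$ of full measure such that $\Omega$ is a generalized $3$-manifold and $\Omega\times\R^2$ is a topological manifold.
\end{coro}

\begin{rmk}
We do not prove that $\Omega$ itself is a manifold. Thus Corollary \ref{coro:hnw} answers Problem \ref{pbm:hnw} in dimension $3$ only after multiplication by $\R^2$. There are generalized $3$-manifolds which are not manifolds but become manifolds after this multiplication \cite{dav2}, and we do not know whether one of them can occur here.
\end{rmk}

The same tools show that in low dimensions the topology of a manifold determines the rectifiable dimension of any $\RCD$ structure on it.

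\begin{thm}
\label{thm:dim}
Let $X$ be an $\RCD(K,N)$ space of rectifiable dimension $n\geq1$ which has an open subset homeomorphic to $\R^m$. If $m\leq4$ or $n\leq3$, then $m=n$.
\end{thm}

The closest earlier works are those of Bru\`e--Deng \cite{bd} and Bru\`e--Pigati--Semola \cite{bpis}. The latter study non-collapsed three-dimensional spaces through the theory of generalized manifolds, using the conical structure at most scales, which is not available to us. The former, following an idea of Chen \cite{chen}, start from the fact that a geodesic made of regular points locally separates a two-dimensional space. We also use such geodesics, but to transport cohomology classes. The way in which we pass from these classes to duality is modeled on the classical proof of Poincar\'e duality by the Thom class of the diagonal. The extension of maps over skeleta is the usual one in controlled topology, as in \cite{gpw}.

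Section \ref{sec:outline} outlines the proof, and Section \ref{sec:prelim} states the results that we quote. In Section \ref{sec:flat} we study almost Euclidean balls and define the cohomology class of a regular point. Section \ref{sec:duality} contains the main argument. The theorems and the corollary are proved in Section \ref{sec:proof}.

\section{Outline of the proof}
\label{sec:outline}

Two modifications of $\R^3$ explain the role of $H_2$. If we remove an open ball, then the class in $H^3_c$ dual to a point becomes zero. If we collapse a round circle to a point, then this point has a neighborhood which is a cone over a torus. Each modification creates a nonzero class in $H_2$. We will show that when there are no such classes, the regular set forces duality to hold at every nearby point.

Assume that (b) fails at a regular point $x$. The proof has five steps.

\begin{enumerate}[(I).]
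\item Loops in an almost Euclidean ball contract in a ball of comparable size. Hence $2$-complexes in $\R^3$ can be lifted to $X$.
\item Each regular point $y$ defines a class $c_y\in H^3_c$, up to sign. This class does not change along a path of uniformly regular points, and such paths are dense among all paths.
\item By (I), we can cut $2$-cycles along annuli centered at $x$. Finite generation then implies that, near $x$, the classes in $H^2_c$ die in a slightly larger ball, while $c_x$ is nonzero with all coefficients.
\item Moving $c_y$ around loops, we deduce that the local cohomology in degrees at most $2$ vanishes at \emph{every} point near $x$. Then the classes $c_y$ make the constant sheaf, suitably shifted, a direct summand of the dualizing complex. This determines the remaining degrees and gives a generalized manifold.
\item We replace $x$ by a Euclidean $3$-ball. The new space is a generalized manifold with manifold points, so the theorems of Quinn, Daverman and Edwards apply to its product with $\R^2$.
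\end{enumerate}

\section{Preliminaries}
\label{sec:prelim}

We write $A_{s,r}(y)=\{p:s<d(y,p)<r\}$. The symbol $\Psi(\delta)$ denotes a quantity which tends to $0$ with $\delta$ when the other parameters are fixed. Geodesics are always minimizing.

\subsection{RCD spaces}
We assume that $2\leq N<\infty$, that the measure has full support, and that the space is not a point.

\begin{enumerate}[(R1)]
\item An $\RCD(K,N)$ space is proper, geodesic and of finite topological dimension. After normalizing measures, the class is compact under pointed measured Gromov--Hausdorff convergence, and the splitting theorem holds when $K=0$ \cite{gigli}. The rectifiable dimension is lower semicontinuous under this convergence \cite{kita}.

\item For every $y$ and $R>0$ there is $r>0$ such that every loop in $B_r(y)$ is contractible in $B_R(y)$ (Wang \cite{wang}). The universal cover is again an $\RCD(K,N)$ space (Mondino--Wei \cite{mw}).

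\item For $\nu\times\nu$-almost every pair $(y,y')$, there is a unique geodesic from $y$ to $y'$, almost every point on it is regular, and it can be extended as a geodesic beyond either one of its endpoints. Moreover, if $\gamma:[0,\ell]\to X$ is any geodesic and $I\subset(0,\ell)$ is compact, then there are $C,\alpha,r_0>0$ such that
$$d_{GH}\big((B_r(\gamma(s)),\gamma(s)),(B_r(\gamma(t)),\gamma(t))\big)\leq Cr|s-t|^\alpha$$
for $s,t\in I$ and $r\leq r_0$ (Deng \cite{deng}, after \cite{cn}).

\item Suppose that pointed $\RCD(K,N)$ spaces $X_i$ of rectifiable dimension $n$ converge to a space of rectifiable dimension $n$. Let $H_i$ be groups of measure preserving isometries of $X_i$ whose displacements tend to $0$, uniformly on bounded sets. Then $H_i$ is trivial for large $i$ (Santos-Rodr\'iguez--Zamora \cite{sz}).

\item If $|K|R^2\leq1$, then there is a Lipschitz function $\rho:X\to[0,1]$, equal to $1$ on $B_R(y)$ and supported in $B_{2R}(y)$, with $R|\nabla\rho|+R^2|\Delta\rho|\leq C(N)$ \cite{mn}. If $w$ is bounded and Lipschitz with bounded Laplacian, then $X$, with length element $e^w\,ds$ and measure $e^{2w}\nu$, is an $\RCD(K',N+1)$ space whenever
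$$K'\leq e^{-2w}\big(K-\Delta w-(N-1)(N-2)|\nabla w|^2\big)$$
almost everywhere (Han--Sturm \cite{hs}).
\end{enumerate}

\subsection{Cohomology}
We write $H_k$ for singular homology with integer coefficients, and $H^k$ for sheaf cohomology \cite{bredon}. The coefficients of $H^k$ are an abelian group $G$ or a locally constant sheaf. For a compact set $C$, the cohomology with supports in $C$ is denoted by $H^k_C$. It can be computed in any open neighborhood of $C$. For an open set $V$, the group $H^k_c(V)$ is the direct limit of the $H^k_C$ over $C\subset V$. Thus a class in $H^k_c(V)$ defines a class in $H^k_c(W)$ for every open $W\supset V$, and we use the same letter for both.

For compact $C\subset V$ there are natural exact sequences
\begin{gather}
H^{k-1}(V\setminus C)\longrightarrow H^k_C\longrightarrow H^k(V),\label{eq:seq1}\\
H^{k-1}(C)\longrightarrow H^k_c(V\setminus C)\longrightarrow H^k_c(V)\longrightarrow H^k(C).\label{eq:seq2}
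\end{gather}
In particular,
\begin{equation}
\label{eq:point}
H^k_c(V\setminus\{y\})\cong H^k_c(V)\qquad\text{for }k\geq2 .
\end{equation}

There is a natural map from $H^k_C(G)$ to the singular cohomology of $(X,X\setminus C)$. Hence a class $a\in H^k_c(V;G)$ has a value $\langle a,Z\rangle\in G$ on every singular $k$-chain $Z$ whose boundary lies outside $V$. By (R2), the complex of sheaves of singular cochains on $X$ has cohomology sheaves $G$ in degree $0$ and $0$ in degree $1$. So the map to singular cohomology is \emph{bijective for $k\leq1$ and injective for $k=2$}, and the same holds for $H^k(V;G)$; see \cite[Section III.1]{bredon}.

\subsection{Generalized manifolds}
We will use three topological results.

\begin{enumerate}[(T1)]
\item Let $Y$ be an open subset of $X$. Suppose that for all nonempty connected open $V\subset Y$ we have classes $c_V\in H^3_c(V;\Z)$ of infinite order, compatible with inclusions. Suppose also that each point of each such $V$ has a connected neighborhood $V'$ for which the image of $H^*_c(V';\Z)\to H^*_c(V;\Z)$ is $\Z c_V$. Then $Y$ is a generalized $3$-manifold of topological dimension $3$, and $H_k(V)\cong H^{3-k}_c(V;\Z)$, naturally in $V$.

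Indeed, the assumptions say that $Y$ is an orientable cohomology manifold over $\Z$. So it is cohomologically locally connected and satisfies duality \cite[Sections V.9, V.16]{bredon}. By universal coefficients it is then locally connected in all degrees for \v{C}ech homology. Together with (R2), this gives local $k$-connectedness for all $k$, by the theorem of Hurewicz and Newman \cite{newman}. As $Y$ is finite-dimensional, it is locally contractible.

\item (Local Hurewicz theorem, see \cite[Chapter 0]{dv}.) Let $k\geq 2$ and let $V\subset V_0\subset\dots\subset V_k$ be connected open subsets of $X$. If $H_k(V)\to H_k(V_0)$ is zero and $\pi_j(V_j)\to\pi_j(V_{j+1})$ is trivial for $j<k$, then $\pi_k(V)\to\pi_k(V_k)$ is trivial.

\item Let $Y$ be a connected generalized $3$-manifold. If $Y\times\R^2$ has one point with a Euclidean neighborhood, then $Y\times\R^2$ is a manifold. Indeed, it has a resolution by Quinn \cite{quinn} and the disjoint disks property by Daverman \cite{dav1}, so Edwards' theorem \cite{dav2} applies.
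\end{enumerate}

\section{Local topology at almost Euclidean scales}
\label{sec:flat}

In this section $X$ is an $\RCD(K,N)$ space and $n\geq 1$ is its rectifiable dimension.

Let $0<\delta\leq\frac1{10}$. We say that the pair $(y,r)$ is \emph{$\delta$-flat} if $|K|r^2\leq\delta^2$ and there is a continuous map $\varphi:B_{r/\delta}(y)\to\R^n$, called a \emph{chart}, such that
$$\varphi(y)=0,\qquad \big||\varphi(p)-\varphi(q)|-d(p,q)\big|\leq\delta r ,$$
and every point of $B_{r/(2\delta)}(0)$ is within $\delta r$ of the image. A Gromov--Hausdorff approximation can be made continuous by a partition of unity, so this is the usual notion up to a change of $\delta$.

At a regular point $x$, the pair $(x,r)$ is $\delta(r)$-flat with $\delta(r)\to0$ as $r\to0$. We fix corresponding charts $\varphi_r$. By restricting and translating them, we see that for all $\delta,\eta>0$ there is $r_0>0$ such that
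\begin{equation}
\label{eq:flat}
(y,s)\text{ is $\delta$-flat whenever }0<s\leq r_0\text{ and }s\geq\eta\, d(x,y).
\end{equation}

\subsection{Loops and annuli}
The first lemma depends on the fact that $n$ is the rectifiable dimension of $X$ itself, which leaves no room for a collapsed circle.

\begin{lmm}
\label{lmm:loops}
There are $\delta_1(N)>0$ and $\Lambda(N)$ such that, if $(y,r)$ is $\delta_1$-flat, then every loop in $B_r(y)$ is contractible in $B_{\Lambda r}(y)$.
\end{lmm}

\begin{proof}
Suppose not. After scaling, we find $R_i\to\infty$ and $\RCD(-R_i^{-2},N)$ spaces $(X_i,y_i)\to(\R^n,0)$ of rectifiable dimension $n$, such that some loop in $B_1(y_i)$ is not contractible in $B_{2R_i}(y_i)$.

We first make a neighborhood of $y_i$ complete. Let $\rho$ be the function in (R5) for $y_i$ and $R_i$, and set $\rho_j=\frac{j\rho+1}{j+1}$ and $w_j=-\log\rho_j$. Then
$$e^{-2w_j}|\nabla w_j|^2=|\nabla\rho_j|^2,\qquad e^{-2w_j}\Delta w_j=|\nabla\rho_j|^2-\rho_j\Delta\rho_j .$$
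By (R5), the change by $w_j$ gives an $\RCD(-CR_i^{-2},N+1)$ space, with $C=C(N)$. Let $\Omega_i\subset B_{2R_i}(y_i)$ be the component of $\{\rho>0\}$ containing $y_i$, with length element $\rho^{-1}ds$ and measure $\rho^{-2}\nu$. Since $\rho$ is Lipschitz, the balls of a fixed radius about $y_i$ in the changed metrics stay in a compact subset of $\Omega_i$ as $j\to\infty$. Hence these pointed spaces converge to $\Omega_i$, which is therefore an $\RCD(-CR_i^{-2},N+1)$ space. Nothing has changed on $B_{R_i/3}(y_i)$. So $\Omega_i$ has rectifiable dimension $n$, and $\Omega_i\to\R^n$.

Let $(\tilde\Omega_i,\tilde y_i)$ be the universal cover, with deck group $\Gamma_i$. It also has rectifiable dimension $n$. A subsequence converges equivariantly to $(Y,\Gamma)$, where $Y$ is an $\RCD(0,N+1)$ space and $Y/\Gamma=\R^n$. Lines lift from $\R^n$ to $Y$. By the splitting theorem, $Y=\R^n\times Y'$ and the quotient map is the projection. By lower semicontinuity of the dimension, $Y'$ is a point. Thus $\Gamma$ is trivial.

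It follows that the elements of $\Gamma_i$ which move $\tilde y_i$ by at most $2$ have displacements tending to $0$ on bounded sets. For large $i$ they form a group, and this group is trivial by (R4). So the translates of $B_1(\tilde y_i)$ are disjoint, and $B_1(y_i)$ is evenly covered. Hence every loop in $B_1(y_i)$ is contractible in $\Omega_i$, a contradiction.
\end{proof}

\begin{lmm}
\label{lmm:lift}
Fix $0<a'<a<b<b'$. Let $(y,r)$ be $\delta$-flat with chart $\varphi$, where $\delta$ is small in terms of these constants and $N$.
\begin{enumerate}[(i).]
\item Let $P$ be a finite complex of dimension at most $2$, and let $Q$ be a subcomplex. Suppose that $f:P\to B_{b'r}(0)$ and $g:Q\to B_{r/\delta}(y)$ are continuous and $\varphi g=f|_Q$. Then $g$ extends continuously to $P$, with $|\varphi g-f|\leq\Psi(\delta)r$.
\item The inclusion $A_{ar,br}(y)\subset A_{a'r,b'r}(y)$ is zero on reduced $H_0$ if $n\geq2$, and on $H_1$ if $n\geq3$.
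\end{enumerate}
\end{lmm}

\begin{proof}
Subdivide $P$ so that the images of simplices under $f$ and $g$ have diameter at most $\delta r$. Send each vertex $v\notin Q$ to a point whose image under $\varphi$ is within $\delta r$ of $f(v)$, and each edge outside $Q$ to a geodesic. The boundary of each triangle is then mapped into a ball $B_{\sqrt\delta r}(y')$, centered at the image of a vertex. The pair $(y',\sqrt\delta r)$ is $\sqrt\delta$-flat. By Lemma \ref{lmm:loops} we can fill the triangle in $B_{\Lambda\sqrt\delta r}(y')$. This proves (i).

Euclidean annuli are connected for $n\geq2$ and simply connected for $n\geq3$. So (ii) follows from (i), with $P$ an interval or a disk and $Q=\partial P$.
\end{proof}

Next we show that classes in $H^2_c$ are detected by absolute cycles.

\begin{lmm}
\label{lmm:detect}
Let $n\geq3$. There is $\delta_2(N)>0$ such that the following hold for every $\delta_2$-flat pair $(y,r)$ and every abelian group $G$.
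\begin{enumerate}[(i).]
\item The map $H^1_c(B_r(y);G)\to H^1_c(B_{20r}(y);G)$ is zero.
\item If $a\in H^2_c(B_r(y);G)$ is nonzero in $H^2_c(B_{20r}(y);G)$, then $\langle a,z\rangle\neq0$ for some singular $2$-cycle $z$ in $B_{20r}(y)$. If moreover $(y,s)$ is $\delta_2$-flat for all $s\leq r$, then $z$ can be chosen to avoid $y$.
\end{enumerate}
\end{lmm}

\begin{proof}
All balls and annuli in this proof are centered at $y$. We claim that
\begin{equation}
\label{eq:H1}
H_1(X,X\setminus\bar B_{8r})\longrightarrow H_1(X,X\setminus\bar B_{4r})\quad\text{is zero}.
\end{equation}
By excision, a class on the left is represented by a chain in $B_{16r}$ with boundary in $A_{8r,16r}$. By Lemma \ref{lmm:lift} we can close it up with a chain in $A_{6r,17r}$. The resulting cycle bounds in $X$ by Lemma \ref{lmm:loops}. This proves \eqref{eq:H1}, and (i) follows.

We prove (ii) first under the additional assumption. By \eqref{eq:point}, the class $a$ comes from $H^2_C(G)$, where $C=\{s\leq d(y,\cdot)\leq r\}$ and $s>0$. Suppose that $a$ vanishes on all cycles in $B_{20r}\setminus\{y\}$. Let $C'=\{s/4\leq d(y,\cdot)\leq4r\}$. A class in $H_2(X,X\setminus C')$ is represented by a chain in $A_{s/8,8r}$ with boundary in $A_{s/8,s/4}\cup A_{4r,8r}$. By Lemma \ref{lmm:lift}, this boundary bounds in $A_{s/16,s/2}\cup A_{2r,16r}$, which is disjoint from $C$. So we can close up the chain without changing the value of $a$, and this value is $0$.

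In particular, $a$ vanishes on $H_2(X,X\setminus\bar B_{4r})$. As a singular class it therefore lies in $\mathrm{Ext}(H_1(X,X\setminus\bar B_{4r}),G)$. By \eqref{eq:H1}, it is zero in the singular cohomology of $(X,X\setminus\bar B_{8r})$. The map to singular cohomology is injective in degree $2$, so $a=0$ in $H^2_c(B_{20r};G)$, a contradiction.

Without the additional assumption, we use $C=\bar B_r$ and $C'=\bar B_{4r}$ and omit the inner annuli.
\end{proof}

\subsection{The class of a regular point}
Fix a small $\delta_0=\delta_0(N)$, and call a pair \emph{flat} if it is $\delta_0$-flat. Let $(y,r)$ be flat, with chart $\varphi$. The set $\varphi^{-1}(0)$ is a compact subset of $\bar B_{\delta_0r}(y)$. Pulling back a generator of $H^n(\R^n,\R^n\setminus\{0\};\Z)$, we obtain a class
$$c(y,r)\in H^n_c(B_{2r}(y);\Z).$$
This class may be zero, as happens near a hole. We say that two flat pairs $(y,r)$ and $(y',r')$ are \emph{adjacent} if, after exchanging them if necessary, $r/2\leq r'\leq r$ and $d(y,y')\leq r/2$.

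\begin{lmm}
\label{lmm:adjacent}
If $\delta_0$ is small enough, then for adjacent pairs and any choice of charts we have $c(y,r)=\pm c(y',r')$ in $H^n_c(B_{2r}(y)\cup B_{2r'}(y');\Z)$.
\end{lmm}

\begin{proof}
An almost isometry between Euclidean balls is close to an isometry. Hence there are $O\in O(n)$ and $v\in\R^n$ such that the charts satisfy $|\varphi'-O\varphi-v|\leq\Psi(\delta_0)r$ on $B_{4r}(y)$. Evaluating at $y$ gives $|v|\leq r/2+\Psi(\delta_0)r$. So during the linear homotopy from $\varphi'$ to $O\varphi$ on $B_{4r}(y)$, all zeros stay in the compact set $\bar B_r(y)$. The lemma follows from homotopy invariance, with sign $\det O$.
\end{proof}

In particular, $c(y,r)$ is independent of the chart up to sign. If $y$ is regular and $W$ is an open neighborhood of $y$, then the class $c(y,r)\in H^n_c(W;\Z)$ is independent of small $r$, again up to sign. We denote it by $c_y$. If $E$ is a locally constant sheaf on $W$ and $e\in E_y$, then $e$ defines a map $\Z\to E$ near $y$. We denote the image of $c_y$ by $c_y\cdot e\in H^n_c(W;E)$.

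We call a path $\gamma:[0,1]\to X$ \emph{regular} if for every $\delta$ there is $r_0>0$ such that $(\gamma(t),r)$ is $\delta$-flat for all $t$ and all $r\leq r_0$.

\begin{lmm}
\label{lmm:transport}
Let $\gamma$ be a regular path from $y$ to $y'$ in an open set $W$. Let $E$ be a locally constant sheaf on $W$, let $e\in E_y$, and let $e'\in E_{y'}$ be its transport along $\gamma$. Then $c_y\cdot e=\pm c_{y'}\cdot e'$ in $H^n_c(W;E)$.
\end{lmm}

\begin{proof}
Choose $r$ so small that $(\gamma(t),s)$ is flat for all $s\leq r$, and that the balls $B_{3r}(\gamma(t))$ lie in $W$ and $E$ is constant on them. Divide $\gamma$ into arcs of diameter at most $r/2$, and apply Lemma \ref{lmm:adjacent} to consecutive endpoints.
\end{proof}

\begin{lmm}
\label{lmm:generic}
There is a set $\cG\subset R_n(X)$ of full measure with the following properties.
\begin{enumerate}[(i).]
\item Every path with endpoints in $\cG$ is a uniform limit of regular paths with the same endpoints.
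\item If $x$ is regular and $W$ is an open neighborhood of $x$, then $c_x=\pm c_y$ in $H^n_c(W;\Z)$ for some $y\in\cG\cap W$.
\end{enumerate}
Consequently, if $W$ is connected and open, then the classes $c_y\in H^n_c(W;\Z)$ of all regular points $y\in W$ agree up to sign.
\end{lmm}

\begin{proof}
Let $(y,y')$ be a pair as in (R3), with geodesic $\gamma$. Each closed half of $\gamma$ lies in the interior of a longer geodesic. By the H\"older estimate, the maps $t\mapsto(X,r^{-1}d,\gamma(t))$ are equicontinuous as $r\to0$. They converge to $\R^n$ for a dense set of $t$, hence uniformly. So $\gamma$ is a regular path.

Let $\cG$ be the set of points which are joined to almost every point by a regular geodesic. It has full measure by Fubini's theorem. Given a path, choose closely spaced points of $\cG$ near it. Any two consecutive ones are joined by regular geodesics to a common nearby point. This proves (i).

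For (ii), we recall why, for small $r$, the set of $y\in B_r(x)$ such that $(y,s)$ is flat for all $s\leq2r$ has positive measure. An almost Euclidean ball carries an almost splitting map to $\R^n$. By the maximal function estimate, this map is almost splitting at all smaller scales around most points. At each such point and scale, $X$ is therefore close to a product $\R^n\times Y'$. These three facts are proved for $\RCD$ spaces in \cite{bpas}. By compactness and lower semicontinuity of the dimension, $Y'$ can be taken to be a point.

Choose such a $y$ in $\cG$, with $r$ so small that $B_{5r}(x)\subset W$. In the sequence
$$\dots,(y,r/2),(y,r),(y,2r),(x,2r),(x,r),(x,r/2),\dots$$
consecutive pairs are adjacent. This proves (ii). The last assertion follows from (i), (ii) and Lemma \ref{lmm:transport}.
\end{proof}

\section{Duality near a regular point}
\label{sec:duality}

In this section $n=3$, the point $x$ is regular, and we assume that
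\begin{equation}
\label{eq:fg}
L=\im\big(H_2(U_0)\to H_2(X)\big)\text{ is finitely generated for some neighborhood $U_0$ of $x$}.
\end{equation}
We will use this through the fact that every increasing sequence of subgroups of $L$ stabilizes. Balls and annuli written without a center are centered at $x$.

\subsection{Two consequences of finite generation}

\begin{prop}
\label{prop:fg}
For all sufficiently small $r$, the balls $U=B_r$ and $U^+=B_{20r}$ have the following properties, for every abelian group $G$.
\begin{enumerate}[\rm (P1)]
\item The map $H^2_c(U;G)\to H^2_c(U^+;G)$ is zero.
\item For every nonzero $g\in G$, we have $c_x\cdot g\neq0$ in $H^3_c(U^+;G)$.
\end{enumerate}
\end{prop}

\begin{proof}
We divide the proof into three parts.

\smallskip
\emph{Part 1.} Suppose that (P1) fails for arbitrarily small $r$. By Lemma \ref{lmm:detect}, we can choose inductively radii $r_k$, classes $a_k\in H^2_c(B_{r_k};G_k)$ and cycles $z_k$ in $U_0\setminus\{x\}$, such that $\langle a_k,z_k\rangle\neq0$ and $B_{r_k}$ is disjoint from $z_1,\dots,z_{k-1}$. Then $a_k$ defines a homomorphism on $H_2(X)$ which kills $z_1,\dots,z_{k-1}$ but not $z_k$. The subgroups of $L$ generated by $z_1,\dots,z_k$ are thus strictly increasing, a contradiction.

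\smallskip
\emph{Part 2.} To prove (P2), we need the local degree of a $3$-chain. For $y\neq x$ close to $x$, set
$$\bar c_y=c\big(y,\tfrac1{100}d(x,y)\big).$$
This is defined by \eqref{eq:flat}. For small $0<s\leq t$, we have:
\begin{enumerate}[(1)]
\item The classes $\bar c_y$ with $s\leq d(x,y)\leq t$ agree up to sign in $H^3_c(A_{s/2,2t};\Z)$.
\item If $d(x,y)=t$, then $\bar c_y=\pm c_x$ in $H^3_c(B_{10t};\Z)$.
\end{enumerate}
For (1), join two such points in $A_{0.9s,1.1t}$ by radial geodesics and Lemma \ref{lmm:lift}(ii), and apply Lemma \ref{lmm:adjacent} along this path. For (2), double the radius at $y$ until it lies in $[2t,4t]$, move the center to $x$, and then halve the radius repeatedly.

If $Z$ is a singular $3$-chain whose boundary misses $B_{d(x,y)/50}(y)$, we set $\deg(Z,y)=|\langle\bar c_y,Z\rangle|$. By (1), this number is constant on $\{s\leq d(x,\cdot)\leq t\}$ whenever $\partial Z$ misses $A_{s/2,2t}$.

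For small $\rho$, Lemma \ref{lmm:lift}(i) gives a map $\sigma_\rho:\sphere^2\to A_{0.99\rho,1.01\rho}$ with $|\varphi_\rho\sigma_\rho(v)-\rho v|\leq\rho/1000$. We regard it as a singular cycle. The degree jumps across it:
\begin{enumerate}[(1)]
\setcounter{enumi}{2}
\item Suppose that $\partial Z-\sigma_\rho$ lies outside $B_{100\rho}$. If $d(x,y')=\rho/4$ and $d(x,y'')=4\rho$, then $\deg(Z,y')$ and $\deg(Z,y'')$ differ by $1$.
\end{enumerate}
Indeed, subdivide $Z$ finely and let $Z'$ consist of the simplices which meet $\bar B_{10\rho}$. Up to subdivision, $\partial Z'=\sigma_\rho+w$, where $w$ is a cycle in $A_{10\rho,11\rho}$. For $y=y',y''$ we can compute $\bar c_y$ with the chart $\varphi_\rho-\varphi_\rho(y)$. So $\deg(Z,y)$ is the absolute value of the winding number of $\varphi_\rho(\partial Z')$ about $\varphi_\rho(y)$. The cycle $\varphi_\rho(w)$ lies outside $B_{9\rho}(0)$ and has the same winding number about both points. The cycle $\varphi_\rho(\sigma_\rho)$ has winding number $1$ about $\varphi_\rho(y')$ and $0$ about $\varphi_\rho(y'')$. This proves (3).

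\smallskip
\emph{Part 3.} If (P2) holds for one radius, then it holds for all smaller ones. Suppose that it never holds. For each small $r$, there is then a nonzero $g\in G$ with $c_x\cdot g=0$ in $H^3_c(B_r;G)$. Choose $y$ with $d(x,y)=r/10$. By (2) and \eqref{eq:point}, we have $\bar c_y\cdot g=0$ in $H^3_c(B_r\setminus\{x\};G)$, and hence in $H^3_c(A_{s,r};G)$ for some $0<s<r/20$.

In this way we obtain annuli $A_j=A_{s_j,r_j}$ with $r_{j+1}\leq10^{-6}s_j$, points $y_j$, and nonzero elements $g_j\in G_j$ such that
$$\bar c_{y_j}\cdot g_j=0\quad\text{in }H^3_c(A_j;G_j).$$
Let $e_j$ be the order of $g_j$, with $e_j=0$ if the order is infinite. Then $e_j\neq1$, and $e_j$ divides $\deg(Z,y_j)$ whenever $\partial Z$ misses $A_j$.

Let $\sigma^j=\sigma_{100r_j}$. This sphere lies between $A_{j-1}$ and $A_j$, and we may assume that it lies in $U_0$. By \eqref{eq:fg}, there is $k_0$ such that for each $k>k_0$ we can find integers $\lambda_{ki}$ and a $3$-chain $Z_k$ in $X$ with
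$$\partial Z_k=\sigma^k-\sum_{i\leq k_0}\lambda_{ki}\sigma^i .$$
By (1) and (3), there are nonnegative integers $p_k,q_k$ with $|p_k-q_k|=1$ such that
$$\deg(Z_k,y_j)=p_k\quad\text{for }j\geq k,\qquad\deg(Z_k,y_j)=q_k\quad\text{for }k_0\leq j<k .$$
For $k_0\leq j<k$ we get $e_j\mid q_k$ and $e_k\mid p_k$. So the numbers $e_j$ with $j\geq k_0$ are pairwise coprime. Now take $k=k_0+1$. If $p_k=0$, then $q_k=1$ and $e_{k_0}=1$, which is false. Thus $p_k\neq0$. But $p_k$ is divisible by the infinitely many pairwise coprime numbers $e_j\neq1$, $j\geq k$. This contradiction proves (P2).
\end{proof}

\subsection{Local cohomology at all points}
We now pass from the regular points to all points of $U$.

\begin{prop}
\label{prop:gm}
Let $U\subset U^+$ be as in Proposition \ref{prop:fg}. Then $U$ is a generalized $3$-manifold, and $H_k(V)\cong H^{3-k}_c(V;\Z)$, naturally in open subsets $V\subset U$.
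\end{prop}

\begin{proof}
Fix a sign for $c=c_x\in H^3_c(U^+;\Z)$. By (P2), the class $c$ has infinite order. Let $V\subset U$ be nonempty, connected and open. By Lemma \ref{lmm:generic}, the regular points of $V$ define a class in $H^3_c(V;\Z)$ up to sign, and exactly one choice of sign is mapped to $c$. Call it $c_V$. These classes are compatible with inclusions, and $c_V\cdot g\neq0$ for all $g\neq0$.

The first two parts below prove the following statement.
\begin{equation}
\label{eq:low}
\parbox{0.85\textwidth}{Every open neighborhood $V\subset U$ of a point $y$ contains a ball $V'$ centered at $y$ such that $H^k_c(V';G)\to H^k_c(V;G)$ is zero for $k\leq2$ and all $G$.}
\end{equation}
For $k=0$ this is clear, since $X$ is connected.

\smallskip
\emph{Part 1: degree one.} By (R2), choose $V_1=B_\rho(y)\subset V$ whose loops are contractible in $X$.

The set $V_1\setminus\{y\}$ is connected. Otherwise, take regular points $p,q$ in different components. Then $c_p$ and $c_q$ are nonzero elements of different summands of $H^3_c(V_1\setminus\{y\};\Z)$. But they agree up to sign in $H^3_c(V_1;\Z)$, contradicting \eqref{eq:point}.

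Hence the compact set $\{d(y,\cdot)=\rho/2\}$ lies in a compact connected set $S\subset V_1\setminus\{y\}$. Choose a ball $V'\subset B_{\rho/2}(y)$ disjoint from $S$. Let $a\in H^1_C(G)$, where $C\subset V'$ is compact. The image of $a$ in $H^1(V_1;G)$ extends to $X$, so it is zero. By \eqref{eq:seq1}, $a$ is the coboundary of a locally constant function $h$ on $V_1\setminus C$. Every point of $V_1\setminus\bar B_{\rho/2}(y)$ is joined to $S$ by a radial geodesic which misses $C$. So $h$ is constant on this set, and $a=0$ in $H^1_c(V_1;G)$.

\smallskip
\emph{Part 2: degree two.} Choose a ball $V_1$ centered at $y$ with $\bar V_1\subset V$, and then a ball $V'$ whose loops are contractible in $V_1$. Set $W=V\setminus\bar V_1$.

Let $a\in H^2_C(G)$, where $C\subset V'$ is compact. By (P1), $a$ is zero in $H^2(X;G)$. By \eqref{eq:seq1}, it is the coboundary of a class $\alpha\in H^1(X\setminus C;G)$. It is enough to show that $\alpha|_W=0$, for then $a=0$ in $H^2_{\bar V_1}(G)$. By Lemma \ref{lmm:generic} and (R2), every loop in $W$ is freely homotopic in $W$ to a regular loop. So let $\gamma$ be a regular loop in $W$, based at $p$. We must show that $\alpha(\gamma)=0$.

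The class $\alpha$ defines an extension of locally constant sheaves on $X\setminus C$,
$$0\longrightarrow G\longrightarrow E\longrightarrow\Z\longrightarrow0 ,$$
in which transport around $\gamma$ sends a lift $e\in E_p$ of $1$ to $e+\alpha(\gamma)$. By Lemma \ref{lmm:transport},
$$c_p\cdot e=\pm c_p\cdot(e+\alpha(\gamma))\quad\text{in }H^3_c(W;E).$$
Projecting to $\Z$ shows that the sign is $+$, since $c_p$ has infinite order. Thus $c_p\cdot\alpha(\gamma)\in H^3_c(W;G)$ maps to zero in $H^3_c(W;E)$. If $\partial$ is the connecting map of the extension, it follows that
\begin{equation}
\label{eq:tau}
c_p\cdot\alpha(\gamma)=\partial\tau\qquad\text{for some }\tau\in H^2_c(W;\Z).
\end{equation}

By (P1), $\tau=0$ in $H^2_c(U^+;\Z)$. By \eqref{eq:seq2}, the class $\tau\in H^2_c(U^+\setminus\bar V_1;\Z)$ comes from some $\beta\in H^1(\bar V_1;\Z)$. By naturality, $\tau\in H^2_c(U^+\setminus C;\Z)$ comes from $\beta|_C$. This restriction factors through the zero map $H^1(V_1;\Z)\to H^1(V';\Z)$. Hence $\tau=0$ in $H^2_c(U^+\setminus C;\Z)$.

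The extension is defined on all of $U^+\setminus C$. So \eqref{eq:tau} gives $c_p\cdot\alpha(\gamma)=0$ in $H^3_c(U^+\setminus C;G)$, and therefore in $H^3_c(U^+;G)$. By (P2), $\alpha(\gamma)=0$. This proves \eqref{eq:low}.

\smallskip
\emph{Part 3: higher degrees over a field.} Let $\F$ be $\Q$ or $\Z/p$, and let $\omega$ be the dualizing complex of $U$ over $\F$. It exists because $U$ is locally compact and finite-dimensional. By Verdier duality \cite[Chapter III]{ks}, for open $V$ and compact $C$ we have natural isomorphisms
$$H^{-j}(V;\omega)=H^j_c(V;\F)^*,\qquad H^{-j}_C(\omega)=H^j(C;\F)^*.$$
The cohomology sheaf $\mathcal H^{-j}(\omega)$ is thus associated with the presheaf $V\mapsto H^j_c(V;\F)^*$. By \eqref{eq:low}, it vanishes for $j\leq2$. So $\omega$ has no cohomology above degree $-3$, and truncation gives a morphism $\omega\to\mathcal H^{-3}(\omega)[3]$ in the derived category.

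To a functional $\xi$ on $H^3_c(V;\F)$, associate the locally constant function whose value on a component $V_i$ of $V$ is $\xi(c_{V_i})$. This is compatible with restriction, so it defines a map $\mathcal H^{-3}(\omega)\to\F$ to the constant sheaf. We obtain a morphism $\omega\to\F[3]$.

By (P2), there is a functional $\xi$ on $H^3_c(U;\F)$ with $\xi(c_U)=1$. It is an element of $H^{-3}(U;\omega)$, that is, a morphism $\F[3]\to\omega$. The composition
$$\F[3]\longrightarrow\omega\longrightarrow\F[3]$$
is multiplication by $\xi(c_U)=1$. Hence for every open $V\subset U$ there is an injection
$$H^k_c(V;\F)\longrightarrow H^{k-3}_c(V;\omega)=\varinjlim_{C\subset V}H^{3-k}(C;\F)^* .$$
The right side is zero for $k>3$. If $V$ is connected, then connected compact sets are cofinal, and the right side is $\F$ for $k=3$. So for connected $V$,
\begin{equation}
\label{eq:field}
H^3_c(V;\F)=\F c_V,\qquad H^k_c(V;\F)=0\quad\text{for }k>3 .
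\end{equation}

\smallskip
\emph{Part 4: integer coefficients.} Let $V$ be connected and write $H^k=H^k_c(V;\Z)$. We have the universal coefficient sequence
$$0\longrightarrow H^k\otimes\F\longrightarrow H^k_c(V;\F)\longrightarrow\mathrm{Tor}(H^{k+1},\F)\longrightarrow0 .$$
For $k\geq3$ the first map is onto, by \eqref{eq:field}. So for $k\geq4$ the group $H^k$ is torsion free and $H^k\otimes\Q=0$. Thus $H^k=0$.

Let $h\in H^3$. By \eqref{eq:field} with $\F=\Q$, there are integers $q\geq1$ and $l$ with $qh=lc_V$. Reducing modulo $q$ and using (P2), we find that $q$ divides $l$. So $h$ is a multiple of $c_V$ plus a torsion class. Every torsion class comes from $H^2_c(V;\Q/\Z)$ by the Bockstein map.

Apply this to the ball $V'$ in \eqref{eq:low}. Using $G=\Z$ and $G=\Q/\Z$, we see that the image of $H^*_c(V';\Z)\to H^*_c(V;\Z)$ is exactly $\Z c_V$. The proposition now follows from (T1).
\end{proof}

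\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

To apply (T3) we need a manifold point. We produce one by inserting a ball at $x$.

\begin{lmm}
\label{lmm:insert}
In the situation of Proposition \ref{prop:gm}, there are $\rho>0$ and a connected generalized $3$-manifold $X'$ which contains both $B_\rho(x)\setminus\{x\}$ and an open Euclidean $3$-ball as open subsets.
\end{lmm}

\begin{proof}
Let $t$ denote the distance from $x$ in $X$, or from $0$ in $\R^3$. We write $o(t)$ for a bound $\epsilon(t)t$, where $\epsilon(t)\to0$ as $t\to0$.

\smallskip
\emph{Part 1.} Let $(y,s)$ be $\delta_2$-flat with $B_{20s}(y)\subset U$. By duality and Lemma \ref{lmm:detect}(i), the map $H_2(B_s(y))\to H_2(B_{20s}(y))$ is zero. Also $H_3(B_s(y))=0$. By Lemma \ref{lmm:loops} and (T2), there are therefore $\delta_3>0$ and $\Lambda'$ such that
$$\pi_k(B_s(y))\longrightarrow\pi_k(B_{\Lambda's}(y))\quad\text{is trivial for }k\leq3 ,$$
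whenever $(y,s)$ is $\delta_3$-flat and $B_{\Lambda's}(y)\subset U$. By \eqref{eq:flat}, spheres of dimension at most $3$ and diameter $o(t)$ thus bound disks of diameter $o(t)$.

\smallskip
\emph{Part 2.} Let $r_i=2^{-i}$. After composing the charts $\varphi_{r_i}$ successively with orthogonal maps, we may assume that $|\varphi_{r_i}-\varphi_{r_{i+1}}|=o(r_i)$ on $B_{100r_i}(x)$. On $\{r_{i+1}\leq t\leq r_i\}$, interpolate between these two charts linearly in $t$. For small $\rho$, this gives a continuous map
$$\Phi:Y=B_\rho(x)\setminus\{x\}\longrightarrow\R^3\setminus\{0\},\qquad|\Phi-\varphi_{r_i}|=o(r_i)\ \text{ on }A_{r_i/8,8r_i}(x).$$

Triangulate a punctured neighborhood of $0$ with mesh $o(t)$. Send the vertices to approximate preimages under $\Phi$, and extend over the skeleta by Part 1. We get a continuous map $g$ into $Y$ with $|\Phi g(v)-v|=o(t)$, and hence $d(g\Phi(y),y)=o(t)$.

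Near $0$, the map $\Phi g$ is homotopic to the identity along straight segments. Near $x$, the map $g\Phi$ is also homotopic to the identity, with tracks of diameter $o(t)$. To see this, note that $Y$ is an ANR of dimension $3$. So its identity map is homotopic, with tracks $o(t)$, to a map which factors as $Y\to P\stackrel{b}{\to}Y$, where $P$ is a locally finite polyhedron of dimension at most $3$. After subdividing $P$, we construct a homotopy from $b$ to $g\Phi b$ over the skeleta, by Part 1.

\smallskip
\emph{Part 3.} Let $D$ be the closed unit ball in $\R^3$. Set $\Theta=\Phi+\Phi/|\Phi|:Y\to\R^3\setminus D$, and define
$$X'=\{(y,\Theta(y)):y\in Y\}\cup(\{x\}\times D)\subset B_\rho(x)\times\R^3 .$$
This subset is closed, so $X'$ is locally compact, separable and finite-dimensional. It is connected, since every radial geodesic in $Y$ accumulates on $\partial D$. It contains $Y$ and the interior of $D$ as open subsets. It remains to examine a point $p\in\partial D$.

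Let $\hat\Theta:X'\to\R^3$ be the projection. Define $\hat g$ on a neighborhood of $D$ to be the identity on $D$, and by $\hat g((1+t)v)=g(tv)\in Y$ for $|v|=1$ and small $t>0$. A displacement of size $o(t)$ changes $\Phi/|\Phi|$ by $o(1)$. Hence $\hat g$ is continuous. For the same reason, the two homotopies in Part 2 extend continuously by the identity on $D$.

Thus, near $p$, the maps $\hat\Theta$ and $\hat g$ are homotopy inverses, through homotopies which fix $D$ and preserve its complement. It follows that $X'$ is locally contractible at $p$, and that
$$H_*(X',X'\setminus\{p\})\cong H_*(\R^3,\R^3\setminus\{p\}).$$
So $X'$ is a generalized $3$-manifold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (a) holds, then a small neighborhood of $x$ is contractible in $X$, and (b) fails.

Conversely, assume that (b) fails for some neighborhood $U_1$, which we may take to be connected. We claim that \eqref{eq:fg} holds. This needs an argument only when it is the image of $\pi_2(U_1)$ that is finitely generated. In that case, choose a ball $U_0$ centered at $x$ whose loops are contractible in $U_1$. Then $U_0$ lifts to the universal cover of $U_1$. So the image of $H_2(U_0)$ in $H_2(U_1)$ lies in the Hurewicz image of $\pi_2(U_1)$, and the claim follows.

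By Propositions \ref{prop:fg} and \ref{prop:gm}, a ball $U$ centered at $x$ is a generalized $3$-manifold. By Lemma \ref{lmm:insert} and (T3), the space $X'\times\R^2$ is a manifold. Hence so is its open subset $(B_\rho(x)\setminus\{x\})\times\R^2$. Applying (T3) again, now to $U$, we conclude that $U\times\R^2$ is a manifold. This proves (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:hnw}]
Each of the assumptions excludes (b) at every regular point. Let $\Omega$ be the union of the neighborhoods given by (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Let $V\cong\R^m$ be open in $X$, and let $x\in V$ be regular. If $n=3$, then (b) fails at $x$, and comparing local homology groups in (a) gives $m=3$.

In the other cases, it is enough to show that $c(x,r)\neq0$ for all small $r$. Indeed, by Lemma \ref{lmm:adjacent} the map $H^n_c(B_{2s}(x);\Z)\to H^n_c(B_{2r}(x);\Z)$ is then nonzero for all $s<r$. For small $s$ it factors through $H^n_c(\R^m;\Z)$, so $m=n$.

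If $n\leq2$, then Lemma \ref{lmm:lift}(i) lifts the cube $[-3r,3r]^n$ to a singular chain on which $c(x,r)$ has value $\pm1$.

Finally, let $n\geq3$ and $m\leq4$. Let $(y,s)$ be $\min(\delta_1,\delta_2)$-flat, set $\Lambda''=\max(\Lambda,20)$, and assume that $B_{\Lambda''s}(y)\subset V$. We claim that the inclusion $B_s(y)\subset B_{\Lambda''s}(y)$ is zero on all reduced homology. In degree $1$ this is Lemma \ref{lmm:loops}. In degrees $k\geq2$, Poincar\'e duality in $V$ identifies $H_k$ with $H^{m-k}_c$, where $m-k\leq2$. So the claim follows from Lemma \ref{lmm:detect}, because every $2$-cycle in $V$ bounds in $X$.

Now triangulate $[-3r,3r]^n$ with mesh $\eta r$, where $\eta$ is small and fixed. For small $r$, the claim and \eqref{eq:flat} allow us to lift its simplices to singular chains of diameter $\Psi(\eta)r$, by induction on the dimension and compatibly with boundaries. Their sum $Z$ has boundary outside $B_{2r}(x)$. The cycle $\varphi_r(\partial Z)$ is homologous in $\R^n\setminus\{0\}$ to the boundary of the cube. Hence $\langle c(x,r),Z\rangle=\pm1$, and the theorem follows.
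\end{proof}

\end{document}
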